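\documentclass[11pt]{article}

\usepackage{amsfonts, amssymb, amsmath, amsthm, mathtools}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\supp{\mathrm{supp}\,}
\def\tr{\mathrm{tr}\,}
\def\dv{\mathrm{div}\,}
\def\O{\mathrm{O}}
\def\cD{\mathcal D}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cU{\mathcal U}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\sloppy

\title{Oppenheimer-Snyder type collapse and the dust limit\\
for a collisionless gas without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\sc Andr\'easson} and {\sc Rein} have shown that certain spherically symmetric Einstein-Vlasov data with a homogeneous core, which approximate Oppenheimer-Snyder data, collapse to a black hole. We remove both the symmetry and the homogeneity. The key is a well-posedness theorem which covers the Einstein-dust and the Einstein-Vlasov system at once. It implies that every smooth dust spacetime with Cauchy hypersurface $\R^3$ is, on compact sets and with all derivatives, a limit of smooth Einstein-Vlasov spacetimes, and we find the exact rate of convergence. It also implies that the collapse of a smoothed Oppenheimer-Snyder ball to a trapped surface is stable under arbitrary perturbations, of a size which does not depend on the velocity dispersion. Among the perturbed solutions there are some which form a rotating, exactly Kerr black hole with a curvature singularity inside.
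\end{abstract}

\section{Introduction}

The collapsing ball of dust found by {\sc Oppenheimer} and {\sc Snyder} \cite{OS} is the standard picture of how a black hole comes into being. It rests on three idealizations: the matter has no pressure, it is homogeneous, and spacetime is spherically symmetric.

{\sc Andr\'easson} and {\sc Rein} \cite{AR} have removed the first of these. They replaced dust by a collisionless gas with small velocity dispersion and proved that the solution of the Einstein-Vlasov system follows the dust solution until a trapped surface has formed. Their argument depends on the other two idealizations, since it identifies the spherically symmetric solution in a core region with a homogeneous one. They point out that a perturbation argument was not available, because no setting was known in which both matter models give a well-posed problem. Indeed, as the dispersion tends to zero the phase space density tends to a Dirac measure, its Sobolev norms diverge, and the usual Cauchy stability theorem \cite{Ri} gives no uniform control.

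In the present paper we construct such a setting and use it to remove the other two idealizations. Here is an informal statement of the outcome. The precise versions are Theorems~\ref{cold}, \ref{collapse}, and \ref{kerr}.

\begin{theorem}\label{intro}
The following holds without any symmetry assumption.
\begin{itemize}
\item[(a)] Every smooth dust spacetime with Cauchy hypersurface $\R^3$ is, on compact sets, the limit of smooth solutions of the Einstein-Vlasov system with the same initial metric and second fundamental form. For an initial velocity spread $\epsilon^{1/2}$ the metrics converge in every $C^m$ norm at the rate $\epsilon$, and this rate is sharp.
\item[(b)] Oppenheimer-Snyder data, smoothed in an arbitrarily thin boundary layer, have a neighborhood in which all data are free of trapped surfaces and develop a trapped surface enclosing the matter. This one neighborhood contains dust data as well as smooth Vlasov data with arbitrarily small velocity spread.
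\item[(c)] For a suitable smoothing the neighborhood contains smooth Vlasov data which collapse to a rotating black hole. Its exterior is exactly Kerr at late times, and the Kretschmann scalar blows up in its interior.
\end{itemize}
\end{theorem}

If (b) is combined with the Kerr stability theorem in the recent preprint \cite{Hi}, then all sufficiently small, compactly supported perturbations are seen to settle down to a Kerr black hole, cf.\ Corollary~\ref{settle}. Nothing else in the paper depends on \cite{Hi}.

We mention one limitation. The neighborhood in (b) depends on the smoothing. In order to approach the discontinuous Oppenheimer-Snyder density we first choose a thin layer and then a small spread. The particular coupling of the two which is treated in \cite{AR} in spherical symmetry, width $\epsilon$ and spread $\epsilon^{1/2}$, is not covered.

Our method is to write the gas as a superposition of dust streams which move in a common metric. All norms are taken stream by stream, so they do not notice whether the streams are spread out in momentum space or lie on top of each other. The obstacle is a loss of derivatives. If the metric is in $H^{s+2}$, the geodesic equation puts the velocity of a stream in $H^{s+1}$, the continuity equation puts its density in $H^s$, and the Einstein equations return a metric which is only in $H^{s+1}$. For a single dust the classical remedy is to differentiate the Einstein equations along the flow lines \cite{CB58,CBF}. This fails for a continuum of streams, each with its own flow lines. Instead we apply the wave operator to the velocity of each stream. The result satisfies a transport equation without loss, and since the stream is timelike, an elliptic estimate recovers the missing derivative.

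Section~\ref{sec_ev} introduces the stream formulation. The well-posedness theorem is stated in Section~\ref{sec_wp} and proven in Section~\ref{sec_proof}. In Section~\ref{sec_dust} we compare Vlasov solutions with an arbitrary dust solution, and Section~\ref{sec_os} treats gravitational collapse.

We close this introduction with some comments on earlier work. The Cauchy problem for the Einstein-Vlasov system was solved in \cite{CB71}; see also \cite{Ri}. In spherical symmetry, trapped surfaces and black holes were obtained in \cite{Ren,AR10,AKR,An,AR} and recently in \cite{SB}. A Newtonian precursor of \cite{AR} is \cite{RT}. Without symmetry, trapped surfaces are constructed in \cite{AMY} for massless particles from characteristic data of short pulse type, a regime far from dust.

Several of our tools have a history. Writing a Vlasov equation as a system of pressureless fluids is an old idea in plasma physics. For the Vlasov-Poisson system and related equations it was used in \cite{Gr,Ba} and is developed systematically in \cite{BEH}. Elliptic estimates transversal to the flow lines of a single dust appear in \cite{HS,FOW}, where they are applied to the metric. The wave operator is commuted with transport equations in \cite{To}, in connection with null dust, and in \cite{Sa}, for a charged dust in Minkowski space. Prescribing a black hole at a late time and solving backwards, as we do for (c), is in the spirit of \cite{Ren,KU}. To our knowledge, neither a common well-posedness theory for Einstein-dust and Einstein-Vlasov nor the dust limit without symmetry has been obtained before.

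\section{The Einstein-Vlasov system}\label{sec_ev}

\subsection{The system in general coordinates}

Let $g$ be a Lorentz metric of signature $(-+++)$, written in coordinates $(t,x)$ with spacelike slices $\{t=\mathrm{const}\}$. Greek indices run from $0$ to $3$ and Latin ones from $1$ to $3$. We write $\partial$ for the spacetime gradient, $\partial_x$ for the spatial one, and $\nabla$ for the covariant derivative.

The particles have rest mass $1$. Their density $f=f(t,x,p_1,p_2,p_3)\geq0$ on the mass shell is constant along the geodesic flow, which is the Vlasov equation, and
\begin{equation}\label{ee}
\mathrm{Ric}_{\mu\nu}-\tfrac12\,\mathrm{Scal}\;g_{\mu\nu}=8\pi T_{\mu\nu},
\end{equation}
where
\[
T^{\mu\nu}=|g|^{-1/2}\int p^\mu p^\nu f\,\frac{dp_1dp_2dp_3}{p^0}
\]
and $|g|=|\det g|$. If a geodesic is parameterized by $t$ and has tangent $U=(1,v)$, then
\[
\dot v^i=\left(v^i\Gamma^0_{\mu\nu}-\Gamma^i_{\mu\nu}\right)U^\mu U^\nu=:\bigl(A(g,v)\,\partial g\bigr)^i .
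\]
The right hand side is linear in $\partial g$, with coefficients $A$ which are smooth in $(g,v)$.

\subsection{The system in terms of streams}

Let $Y$ be a compact metric space with a Borel probability measure $P$, and let $\av{\phi}=\int_Y\phi_y\,dP(y)$. A family of functions $\phi_y(t,x)$ is called {\em regular} if all its derivatives with respect to $(t,x)$ exist and are continuous in $(t,x,y)$. The same term is used for functions of $(x,y)$.

The stream with label $y\in Y$ has a coordinate density $\sigma_y(t,x)\geq0$ and a coordinate velocity $v_y(t,x)$ such that $U_y=(1,v_y)$ is timelike. With $|U_y|=(-g(U_y,U_y))^{1/2}$, its four-velocity and its rest density are
\[
p_y=U_y/|U_y|,\qquad n_y=|g|^{-1/2}\,|U_y|\,\sigma_y .
\]
The corresponding phase space density is the measure
\begin{equation}\label{fstream}
f(t,x,p)=\int_Y\sigma_y(t,x)\,\delta\bigl(p-p_y(t,x)\bigr)\,dP(y),
\end{equation}
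where $\delta$ refers to the variables $p_1,p_2,p_3$. Its energy momentum tensor is
\begin{equation}\label{Tstream}
T^{\mu\nu}=\av{n\,p^\mu p^\nu}.
\end{equation}
We couple \eqref{ee} and \eqref{Tstream} to the equations
\begin{align}
\partial_tv_y+v_y\cdot\partial_xv_y&=A(g,v_y)\,\partial g\quad\mbox{where }\sigma_y\neq0,\label{geo}\\
\partial_t\sigma_y+\dv(\sigma_yv_y)&=0,\label{cont}
\end{align}
and call the result the {\em stream system}. If nothing depends on $y$, it is the Einstein-dust system. A {\em development} is a regular solution on a relatively open set $\cD\subset\{t\geq0\}$ in which every past inextendible causal curve reaches $t=0$.

\begin{lemma}\label{vlasov}
\begin{itemize}
\item[(a)] Equations \eqref{geo} and \eqref{cont} imply that $\nabla_\mu T^{\mu\nu}=0$.
\item[(b)] If for a development the measure \eqref{fstream} is a smooth function at $t=0$, then it is a smooth function over all of $\cD$, and $(g,f)$ solves the Einstein-Vlasov system.
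\end{itemize}
\end{lemma}

\begin{proof}
Equation \eqref{cont} says that $\nabla_\mu(n_yp_y^\mu)=0$, and \eqref{geo} says that $n_yp_y^\mu\nabla_\mu p_y^\nu=0$. This gives (a).

By \eqref{cont} the measure $\sigma_y\,dx$ is transported along the integral curves of $U_y$, and on each such curve $\sigma_y$ vanishes identically or nowhere. By \eqref{geo} the curves of the second kind are geodesics. Hence $f\,dx\,dp$ is transported by the geodesic flow. In the variables $(x^i,p_i)$ this flow is smooth and Hamiltonian, so it preserves $dx\,dp$. Thus $f$ is the composition of its initial value with the backward flow, and (b) follows.
\end{proof}

\subsection{Initial data}

{\em Data} for the stream system on $\R^3$, or on a ball in $\R^3$, are regular tuples $(h,k,\rho_y,V_y)$. Here $h$ is a Riemannian metric and $k$ is the second fundamental form, with the sign for which $k>0$ means contraction. Moreover, $\rho_y\geq0$ and $V_y$, with $|V_y|_h<1$, are the energy density and the velocity of the stream $y$ as seen by the normal observers. We always require the constraint equations
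\begin{equation}\label{constr}
\mathrm{Scal}_h-|k|_h^2+(\tr k)^2=16\pi\av{\rho},\qquad
\mathrm{div}_h\bigl(k-(\tr k)h\bigr)=8\pi\av{\rho V}.
\end{equation}
In coordinates with lapse $N$ and vanishing shift at $t=0$,
\begin{equation}\label{dict}
\begin{gathered}
g_{00}=-N^2,\quad g_{0i}=0,\quad g_{ij}=h_{ij},\quad\partial_tg_{ij}=-2Nk_{ij},\\
v_y=NV_y,\qquad\sigma_y=\rho_y\sqrt{(1-|V_y|_h^2)\det h}.
\end{gathered}
\end{equation}

We identify tangent vectors with elements of $\R^3$ by means of the $h$-orthonormal frame which the Gram-Schmidt process produces from the coordinate frame. Momenta in this frame are denoted by $q$. Every smooth $\mathring f(x,q)\geq0$ with bounded momentum support arises from streams. To see this, let $Y$ be a large closed ball with normalized Lebesgue measure and put
\[
V_y=y/\sqrt{1+|y|^2},\qquad\rho_y=\mathrm{vol}(Y)\sqrt{1+|y|^2}\,\mathring f(\cdot,y).
\]

For a nearly cold gas a different choice is appropriate. We fix $H\in C^\infty([0,\infty[)$ with $H\geq0$, $H=0$ on $[1,\infty[$, and $\int H(|y|^2)\,dy=1$. Given dust data $(h,k,\rho,V)$ with $\sup|V|_h<1$ and a small $\epsilon>0$, let
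\begin{equation}\label{warm}
Y=\{|y|\leq1\},\quad dP=H(|y|^2)\,dy,\qquad\rho_y=\rho,\quad V_y=V+\epsilon^{1/2}y .
\end{equation}
Since $\av{y}=0$, the constraints \eqref{constr} hold with the same $h$ and $k$. The map $q\mapsto q/\sqrt{1+|q|^2}$ has Jacobian $(1+|q|^2)^{-5/2}$, so these streams represent the smooth function
\begin{equation}\label{feps}
\mathring f_\epsilon(x,q)=\frac{\rho(x)}{\epsilon^{3/2}(1+|q|^2)^3}\,
H\left(\frac1\epsilon\Bigl|\frac{q}{\sqrt{1+|q|^2}}-V(x)\Bigr|^2\right).
\end{equation}

We shall use the following standard fact \cite{CB71,Ri}. Smooth Einstein-Vlasov data with compactly supported $\mathring f$ have a maximal globally hyperbolic development, and every development of an open part of the data embeds isometrically into it.

\section{The well-posedness result}\label{sec_wp}

\subsection{A reduced system}

We work on $[0,T]\times\T^3$, where $\T^3$ is a flat torus. In Section~\ref{sec_dust} the results are transferred to $\R^3$. Given smooth functions $\Gamma^\ast_\mu(t,x)$, let
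\[
W_\mu=g^{\kappa\lambda}\left(\partial_\kappa g_{\lambda\mu}-\tfrac12\partial_\mu g_{\kappa\lambda}\right)-\Gamma^\ast_\mu .
\]
As usual we replace \eqref{ee} by
\begin{equation}\label{redric}
\mathrm{Ric}_{\mu\nu}-\nabla_{(\mu}W_{\nu)}=8\pi\left(T_{\mu\nu}-\tfrac12g_{\mu\nu}T^\lambda{}_\lambda\right),
\end{equation}
the principal part of which is $-\frac12g^{\kappa\lambda}\partial_\kappa\partial_\lambda g_{\mu\nu}$. We impose \eqref{geo} everywhere, drop the sign condition on $\sigma_y$, and allow for a given forcing term $F=(F^1,F^2_y,F^3_y)$. This yields the {\em reduced system}
\begin{align}
g^{\kappa\lambda}\partial_\kappa\partial_\lambda g&=Q(t,x,g,\partial g)+\av{\sigma\,\Theta(g,v)}+F^1,\label{r1}\\
(\partial_t+v_y\cdot\partial_x)v_y&=A(g,v_y)\,\partial g+F^2_y,\label{r2}\\
(\partial_t+v_y\cdot\partial_x)\sigma_y&=-\sigma_y\,\dv v_y+F^3_y.\label{r3}
\end{align}
For $F^1=0$, equation \eqref{r1} is \eqref{redric}. Of the functions $Q$, $\Theta$, and $A$ we only need to know that they are smooth for $(g,v)$ in the open set
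\[
\cU=\bigl\{(g,v)\mid g_{00}<0,\ (g_{ij})>0,\ g(U,U)<0\mbox{ for }U=(1,v)\bigr\}.
\]

\subsection{The solution concept and the result}

\begin{definition}
Let $F$ be regular. A {\em regular solution} of the reduced system is a regular triple $u=(g,v_y,\sigma_y)$ which satisfies \eqref{r1}--\eqref{r3} and for which $(g,v_y)$ takes values in $\cU$. {\em Reduced data} are regular values for $g,\partial_tg,v_y,\sigma_y$ at $t=0$ with $(g,v_y)\in\cU$.
\end{definition}

For integers $s,j\geq0$ and at a fixed time we put
\[
\|\phi\|_s=\sup_{y\in Y}\|\phi_y\|_{H^s(\T^3)},\qquad
\|\phi\|_{s,j}=\sum_{|\gamma|\leq j}\|\partial^\gamma\phi\|_s ,
\]
where $\partial^\gamma$ includes time derivatives, and
\[
|u|_s=\|g\|_{s,2}+\|v\|_{s,2}+\|\sigma\|_{s,1}.
\]
Note that $v$ is measured in the same norm as $g$. We denote by $\|\cdot\|_{C^s}$ the supremum over $(t,x,y)$ of all spacetime derivatives of order at most $s$. The distance between two sets of reduced data and forcing terms, one of which is marked by bars, is
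\[
d_s=\Bigl(\|g-\bar g\|_{s+2}+\|\partial_tg-\partial_t\bar g\|_{s+1}+\|v-\bar v\|_{s+2}+\|\sigma-\bar\sigma\|_{s+1}\Bigr)\Big|_{t=0}+\|F-\bar F\|_{C^{s+2}} .
\]

\begin{theorem}\label{wp}
\begin{itemize}
\item[(a)] For $F=0$, any reduced data launch a regular solution on some time interval. Regular solutions are uniquely determined by their reduced data and $F$.
\item[(b)] Let $\bar u$ be a regular solution on $[0,T]$ with forcing term $\bar F$. There exists $\eta>0$ such that all reduced data and regular forcing terms with $d_3\leq\eta$ launch a regular solution $u$ on $[0,T]$. For every $s\geq3$,
\begin{equation}\label{lip}
\sup_{[0,T]}|u-\bar u|_s+\|g-\bar g\|_{C^s}+\|v-\bar v\|_{C^s}+\|\sigma-\bar\sigma\|_{C^{s-1}}\leq Cd_s ,
\end{equation}
where $C$ depends on $u$ only through an upper bound for $d_s$.
\item[(c)] If $\bar u$ and $\bar F$ do not depend on $y$, then $\eta$ and $C$ do not depend on $(Y,P)$.
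\end{itemize}
\end{theorem}

\subsection{Recovering the full system}

By a {\em past set} we mean a relatively open subset of $\{t\geq0\}$ which contains, with each of its points, the causal past of that point in $\{t\geq0\}$.

\begin{proposition}\label{full}
Let $u$ be a regular solution and let $\cD\subset[0,T]\times\T^3$ be a past set for $g$ on which $F^1$, $F_y^3$, and $\sigma_yF^2_y$ vanish. Assume that on $\cD\cap\{t=0\}$ the constraints \eqref{constr} hold, $\sigma_y\geq0$, and $W=0$. Then $u$ is a development on $\cD$.
\end{proposition}

\begin{proof}
Past inextendible causal curves in $\cD$ reach $t=0$. Equations \eqref{geo} and \eqref{cont} hold on $\cD$, so $\sigma_y\geq0$, and $T$ is divergence free by Lemma~\ref{vlasov}. By \eqref{redric},
\[
\mathrm{Ric}_{\mu\nu}-\tfrac12\,\mathrm{Scal}\;g_{\mu\nu}-8\pi T_{\mu\nu}=\nabla_{(\mu}W_{\nu)}-\tfrac12g_{\mu\nu}\nabla^\lambda W_\lambda .
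\]
We contract this with the unit normal at $t=0$. The left hand side gives zero by the constraints. Since the tangential derivatives of $W$ vanish, the right hand side gives half the normal derivative of $W$, which therefore vanishes too. Taking the divergence of the identity yields $\nabla^\mu\nabla_\mu W_\nu+\mathrm{Ric}_\nu{}^\mu W_\mu=0$. Hence $W=0$ on the past set $\cD$, and \eqref{ee} holds.
\end{proof}

\section{Proof of the well-posedness result}\label{sec_proof}

\subsection{Preliminaries}

Let $s\geq2$. We use the standard inequalities
\begin{align}
\|\phi\psi\|_s&\leq C\left(\|\phi\|_s\|\psi\|_2+\|\phi\|_2\|\psi\|_s\right),\label{prod}\\
\|\partial_x^\gamma(\phi\psi)-\phi\,\partial_x^\gamma\psi\|_0&\leq C\|\phi\|_{s+1}\|\psi\|_{m-1},\qquad1\leq|\gamma|\leq m\leq s+1,\label{comm}
\end{align}
and the fact that composition with a smooth function is bounded and Lipschitz continuous on bounded subsets of $H^s(\T^3)$, cf.~\cite[Chapter~13]{Ta}. By the product and chain rules, the norms $\|\cdot\|_{s,j}$ are algebra norms with the same composition property. Clearly $\|\phi\|_{s+1,j}\leq C\|\phi\|_{s,j+1}$.

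The pairs $(g,v)$ will take values in a compact set $\cK\subset\cU$. After a cut-off we may thus treat $g^{-1},Q,\Theta,A$ as globally smooth functions. The measure $P$ enters the estimates only through $\|\av{\phi}\|_s\leq\|\phi\|_s$, so part (c) of the theorem will need no separate proof.

Given a regular triple $\tilde u$ with $(\tilde g,\tilde v_y)\in\cK$, we let
\[
L=\tilde g^{\mu\nu}\partial_\mu\partial_\nu,\qquad D=\partial_t+\tilde v_y\cdot\partial_x,\qquad\tilde A=A(\tilde g,\tilde v_y).
\]
Suppressing the label $y$, we define for $z=(\phi,w_y,\psi_y)$
\begin{align*}
\cL[\tilde u]z&=\bigl(L\phi,\ Dw-\tilde A\,\partial\phi,\ D\psi\bigr),\\
\cN(\tilde u)&=\bigl(Q(t,x,\tilde g,\partial\tilde g)+\av{\tilde\sigma\,\Theta(\tilde g,\tilde v)},\ 0,\ -\tilde\sigma\,\dv\tilde v\bigr).
\end{align*}
The reduced system then reads $\cL[u]u=\cN(u)+F$. Right hand sides $Z=(Z^1,Z^2,Z^3)$ are measured by
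\[
[Z]_s=\|Z^1\|_{s,1}+\|Z^2\|_{s,2}+\|Z^3\|_{s,1}.
\]

\subsection{The linear estimate}

The next lemma is the heart of the matter. It shows that $w$ is as regular as $\phi$, although $w$ is obtained by integrating $\partial\phi$ along curves.

\begin{lemma}\label{linear}
Let $s\geq2$ and $c_s=1+\|\tilde g\|_{s,2}+\|\tilde v\|_{s,2}$, and assume that $c_{s-1}+c_2\leq\Lambda$ on $[0,T]$. Then for all regular $z$ and $t\in[0,T]$,
\[
|z(t)|_s\leq C\left(|z(0)|_s+\int_0^t\bigl([\cL[\tilde u]z]_s+c_s|z|_2\bigr)\,d\tau\right),
\]
where $C$ depends only on $s,T,\cK,\Lambda$, and the torus.
\end{lemma}

\begin{proof}
The coefficients $\tilde g^{\mu\nu},\tilde v,\tilde A$ are bounded by $C$ in the norms $\|\cdot\|_{s,1}$ and $\|\cdot\|_{2,2}$, and by $Cc_s$ in $\|\cdot\|_{s,2}$. In particular they are bounded in $H^{s+1}$ and in $C^1$. Let $Z=\cL[\tilde u]z$ and
\[
E=\|\phi\|_{s+1,1}+\|w\|_{s+1}+\|Lw\|_s+\|\psi\|_{s+1}+\|Z^1\|_s+\|Z^2\|_{s,1}+\|Z^3\|_s .
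\]

{\em Step 1: $E$ is equivalent to $|z|_s$.}
The algebra property gives $E\leq C|z|_s$. For the converse we solve $L\phi=Z^1$ for $\partial_t^2\phi$ and $D\psi=Z^3$ for $\partial_t\psi$, and obtain
\[
\|\phi\|_{s,2}+\|\psi\|_{s,1}\leq CE .
\]
Since $Dw=\tilde A\,\partial\phi+Z^2$, it follows that $\|Dw\|_{s,1}\leq CE$, and then that $\|w\|_{s,1}\leq CE$. Differentiating $\partial_tw=Dw-\tilde v^j\partial_jw$ we find that
\begin{equation}\label{wtt}
\|\partial_i\partial_tw+\tilde v^j\partial_i\partial_jw\|_s+\|\partial_t^2w-\tilde v^i\tilde v^j\partial_i\partial_jw\|_s\leq CE .
\end{equation}
Hence $\|Lw-e^{ij}\partial_i\partial_jw\|_s\leq CE$, where
\[
e^{ij}=\tilde g^{ij}-\tilde g^{0i}\tilde v^j-\tilde g^{0j}\tilde v^i+\tilde g^{00}\tilde v^i\tilde v^j .
\]
For $\xi\in\R^3\setminus\{0\}$ we have $e^{ij}\xi_i\xi_j=\tilde g^{\mu\nu}\zeta_\mu\zeta_\nu$ with $\zeta=(-\tilde v\cdot\xi,\xi)$. The covector $\zeta$ annihilates the timelike vector $(1,\tilde v)$ and is therefore spacelike. Thus $(e^{ij})$ is positive definite, uniformly on $\cK$. We apply the $H^2$ estimate for elliptic operators with $C^1$ coefficients to $\partial_x^\gamma w$, $|\gamma|\leq s$, and use \eqref{comm} with $m=s$. The result is
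\[
\|w\|_{s+2}\leq C\left(\|e^{ij}\partial_i\partial_jw\|_s+\|w\|_{s+1}\right)\leq CE .
\]
Together with \eqref{wtt} this gives $\|w\|_{s,2}\leq CE$, so $|z|_s\leq CE$.

{\em Step 2: A transport equation for $Lw$.}
We apply $L$ to $Dw=\tilde A\,\partial\phi+Z^2$ and use the identity
\[
L\,\partial\phi=\partial Z^1-(\partial\tilde g^{\mu\nu})\,\partial_\mu\partial_\nu\phi
\]
to eliminate the third order derivatives of $\phi$. Commuting $L$ and $D$ we get
\begin{align*}
D(Lw)={}&\tilde A\,\partial Z^1+LZ^2\\
&-\tilde A\,(\partial\tilde g^{\mu\nu})\,\partial_\mu\partial_\nu\phi+2\tilde g^{\mu\nu}\partial_\mu\tilde A\;\partial_\nu\partial\phi\\
&+(D\tilde g^{\mu\nu})\,\partial_\mu\partial_\nu w-2\tilde g^{\mu\nu}\partial_\mu\tilde v^i\,\partial_\nu\partial_iw\\
&+(L\tilde A)\,\partial\phi-(L\tilde v^i)\,\partial_iw .
\end{align*}
In the norm $\|\cdot\|_s$ the first line is bounded by $C[Z]_s$ and the next two lines by $C|z|_s$. By \eqref{prod} the last line is bounded by $C(c_s|z|_2+|z|_s)$. The quantities $L\phi$, $Dw$, and $D\psi$ are estimated directly from their equations, and altogether
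\begin{equation}\label{rhs}
\|L\phi\|_{s+1}+\|Dw\|_{s+1}+\|D(Lw)\|_s+\|D\psi\|_{s+1}\leq C\left([Z]_s+|z|_s+c_s|z|_2\right).
\end{equation}

{\em Step 3: Energy estimates.}
By \eqref{comm} and the bounds on the coefficients, the usual energy estimates for wave and transport equations hold in the form
\begin{align*}
\|\phi(t)\|_{s+1,1}&\leq C\Bigl(\|\phi(0)\|_{s+1,1}+\int_0^t\|L\phi\|_{s+1}\,d\tau\Bigr),\\
\|\chi(t)\|_m&\leq C\Bigl(\|\chi(0)\|_m+\int_0^t\|D\chi\|_m\,d\tau\Bigr),\qquad m\in\{s,s+1\}.
\end{align*}
For the first one we divide $L$ by $\tilde g^{00}$ before commuting with $\partial_x^\gamma$. The second one is proven for each $y$ separately, and we apply it to $\chi=w$, $Lw$, and $\psi$. The last three terms in $E$ increase by at most $C\int_0^t[Z]_s\,d\tau$, since $[Z]_s$ controls their time derivatives. With \eqref{rhs} and Step~1,
\[
E(t)\leq CE(0)+C\int_0^t\left(E+[Z]_s+c_s|z|_2\right)d\tau .
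\]
Gronwall's lemma and Step~1 complete the proof.
\end{proof}

\begin{lemma}\label{diff}
Let $s\geq2$ and let regular functions satisfy
\[
\cL[\tilde u]u=\cN(\tilde u)+F,\qquad\cL[\tilde u']u'=\cN(\tilde u')+F' .
\]
Assume that $(\tilde g,\tilde v)$ and $(\tilde g',\tilde v')$ take values in $\cK$, and that $|\tilde u|_s$, $|\tilde u'|_s$, $|u'|_{s+1}$, and $[F']_s$ are at most $\Lambda$ on $[0,T]$. Then, with $C=C(s,T,\cK,\Lambda)$,
\[
|(u-u')(t)|_s\leq C\left(|(u-u')(0)|_s+\int_0^t\bigl(|\tilde u-\tilde u'|_s+[F-F']_s\bigr)\,d\tau\right).
\]
\end{lemma}

\begin{proof}
We have
\[
\cL[\tilde u](u-u')=\cN(\tilde u)-\cN(\tilde u')+F-F'+(\cL[\tilde u']-\cL[\tilde u])u' .
\]
The arguments $g,\partial g,v,\partial_xv,\sigma$ of $\cN$ are controlled in $\|\cdot\|_{s,1}$ by $|u|_s$. Hence $[\cN(\tilde u)-\cN(\tilde u')]_s\leq C|\tilde u-\tilde u'|_s$. The last term has the components
\[
(\tilde g'^{\mu\nu}-\tilde g^{\mu\nu})\partial_\mu\partial_\nu g',\qquad
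(\tilde v'-\tilde v)\cdot\partial_xv'-(\tilde A'-\tilde A)\,\partial g',\qquad
(\tilde v'-\tilde v)\cdot\partial_x\sigma' .
\]
It obeys the same bound, provided that $\|g'\|_{s,3}$, $\|\partial_xv'\|_{s,2}$, and $\|\partial_x\sigma'\|_{s,1}$ are bounded. All terms in these norms are controlled by $|u'|_{s+1}$, except for $\|\partial_t^3g'\|_s$. The latter is bounded by solving the equation for $g'$ for $\partial_t^2g'$ and differentiating once. Now we apply Lemma~\ref{linear} and remove the term $c_s|u-u'|_2$ by Gronwall's lemma.
\end{proof}

\subsection{The iteration scheme}

We turn to Theorem~\ref{wp}~(b). Let $\cK\subset\cU$ be a compact neighborhood of the range of $(\bar g,\bar v)$. Choose $\delta\in\,]0,1]$ such that $|u-\bar u|_3\leq\delta$ implies $(g,v)\in\cK$. We take $\eta\leq1$ so small that the given data have values in $\cK$.

Let $u_0=\bar u$. If $u_\ell$ is regular and $|u_\ell-\bar u|_3\leq\delta$ on $[0,T]$, we define $u_{\ell+1}$ as the solution of
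\[
\cL[u_\ell]u_{\ell+1}=\cN(u_\ell)+F
\]
with the given reduced data. This means solving a linear wave equation with smooth coefficients for $g_{\ell+1}$, and then linear transport equations, which depend continuously on the parameter $y$, for $v_{\ell+1}$ and $\sigma_{\ell+1}$. So $u_{\ell+1}$ exists on $[0,T]$ and is regular.

Besides the data, the norm $|u_\ell(0)|_s$ involves the values of $\partial_t^2g_\ell$, $\partial_tv_\ell$, $\partial_t\sigma_\ell$, and $\partial_t^2v_\ell$ at $t=0$, which are found from the equations. The first three are independent of $\ell$ for $\ell\geq2$. The last one also involves $\partial_tv_{\ell-1}(0)$ and is independent of $\ell$ for $\ell\geq3$. Thus only finitely many expressions in the data and $F$ occur. By the algebra property they are locally Lipschitz continuous with respect to $d_s$, with values in $H^s$, $H^{s+1}$, $H^s$, and $H^s$ respectively. For $d_s=0$ they give the values belonging to $\bar u$. Hence, with $C$ depending on a bound for $d_s$,
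\begin{equation}\label{jets}
|(u_\ell-\bar u)(0)|_s\leq Cd_s\ \mbox{ for }\ell\geq0,\qquad
|(u_{\ell+1}-u_\ell)(0)|_s=0\ \mbox{ for }\ell\geq3 .
\end{equation}

\subsection{Bounds on the iterates}

Lemma~\ref{diff} with $s=3$ and $\tilde u'=u'=\bar u$ gives
\[
|(u_{\ell+1}-\bar u)(t)|_3\leq C_1\Bigl(d_3+\int_0^t|u_\ell-\bar u|_3\,d\tau\Bigr),
\]
where $C_1$ does not depend on $\ell$ or $\eta$. We require that $C_1\eta\,e^{C_1T}\leq\delta$. By induction,
\[
|(u_\ell-\bar u)(t)|_3\leq C_1d_3\,e^{C_1t}\leq\delta ,
\]
so all the iterates are defined.

Now let $s\geq4$ and assume that $|u_\ell|_{s-1}$ is bounded uniformly in $\ell$ and $t$. Then the arguments of $\cN(u_\ell)$ are bounded in $H^s$. Since $\partial\cN(u_\ell)$ is an affine function of their first derivatives, $[\cN(u_\ell)]_s\leq C(1+|u_\ell|_s)$. Lemma~\ref{linear} and \eqref{jets} yield
\[
|u_{\ell+1}(t)|_s\leq C\Bigl(1+\int_0^t|u_\ell|_s\,d\tau\Bigr).
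\]
We may assume that $C\geq\sup|\bar u|_s$, and then $|u_\ell(t)|_s\leq Ce^{Ct}$ for all $\ell$. By induction on $s$ the iterates are bounded in every norm $|\cdot|_s$. The bound depends on the data and $F$ only through a bound for $d_s$.

\subsection{Convergence and the stability estimate}

By Lemma~\ref{diff} and \eqref{jets}, for $\ell\geq3$ and every $s\geq3$,
\[
|(u_{\ell+1}-u_\ell)(t)|_s\leq C\int_0^t|u_\ell-u_{\ell-1}|_s\,d\tau .
\]
Hence the iterates converge in every norm $|\cdot|_s$, uniformly on $[0,T]$. The limit $u$ solves the reduced system. The equations provide its higher time derivatives, so it is regular.

Lemma~\ref{diff} with $\tilde u=u$ and $\tilde u'=u'=\bar u$, together with Gronwall's lemma, gives $|u-\bar u|_s\leq Cd_s$. Applied to two solutions with the same data and forcing term, this argument proves uniqueness.

To obtain the rest of \eqref{lip}, we assign the weight $|\gamma|$ to $\partial^\gamma g$ and $\partial^\gamma v$, and the weight $|\gamma|+1$ to $\partial^\gamma\sigma$. The equations express $\partial_t^2g$, $\partial_tv$, and $\partial_t\sigma$ by quantities of at most the same weight. By repeated differentiation, each derivative of weight at most $s$ is obtained, through smooth functions and averages, from derivatives of $F$ of order at most $s$ and from spatial derivatives of $g,\partial_tg,v,\sigma$ of weight at most $s$. By Sobolev's inequality the latter differ from their barred counterparts by at most $C|u-\bar u|_s$. This proves (b) and (c).

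\subsection{Local existence}

Given reduced data, the equations with $F=0$ determine a formal power series in $t$. Let $\bar u$ be its part of degree at most $7$. On a short interval $(\bar g,\bar v)$ takes values in $\cU$, and there $\bar u$ is a regular solution with a forcing term $\bar F$ which is $t^6$ times a regular function. Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[0,1]$, and put $F=(1-\chi(t/t_0))\bar F$. Then $\|F-\bar F\|_{C^5}=\O(t_0)$. For small $t_0$, part (b) provides a solution with the given data and the forcing term $F$, which vanishes on $[0,t_0]$. The proof of Theorem~\ref{wp} is complete.

\section{Relating Vlasov solutions to dust solutions}\label{sec_dust}

\subsection{Stability of dust spacetimes}

A {\em dust spacetime} is a smooth, globally hyperbolic solution $(\cM,\bar g)$ of \eqref{ee} with $\bar T^{\mu\nu}=\bar n\,\bar p^\mu\bar p^\nu$, where $\bar n\geq0$ is smooth and $\bar p$ is a smooth, future pointing unit vector field. Let $\Sigma\cong\R^3$ be a smooth spacelike Cauchy hypersurface with induced data $(\bar h,\bar k,\bar\rho,\bar V)$.

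The perturbed matter will start in a closed set $S$ with $\supp\bar\rho\subset S\subset\Sigma$. Let $\widehat S$ be the union of the integral curves of $\bar p$ through $S$; this is a closed subset of $\cM$. We assume that $\bar p$ is geodesic in a neighborhood of $\widehat S$.

\begin{remark}\label{extend}
This assumption is used only near a compact part of $\widehat S$, and for $S=\supp\bar\rho$ it can always be arranged there by changing $\bar p$ in the vacuum region. Indeed, consider the geodesics which leave $\Sigma$ with tangent $\bar p$. Those which start in $S$ are integral curves of $\bar p$, by the Bianchi identity. Since $S$ is the closure of an open set, the two flow maps agree to first order along them. So the geodesic flow map is injective and has invertible differential on the compact set in question, and it is a diffeomorphism near that set. Its tangent field equals $\bar p$ on $\widehat S$ and on $\Sigma$, and can be joined to $\bar p$ by a cut-off.
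\end{remark}

For data on a closed ball $B\subset\Sigma$ we put
\begin{align*}
\Delta_s={}&\|h-\bar h\|_{H^{s+2}(B)}+\|k-\bar k\|_{H^{s+1}(B)}\\
&+\sup_{y\in Y}\left(\|V_y-\bar V\|_{H^{s+2}(B)}+\|\rho_y-\bar\rho\|_{H^{s+1}(B)}\right).
\end{align*}
No derivative with respect to the momentum occurs here. Distances and $C^s$ norms on $\cM$ refer to a fixed auxiliary Riemannian metric.

\begin{theorem}\label{stab}
Let $K\subset J^+(\Sigma)$ be compact. There exist a closed ball $B\subset\Sigma$ and $\eta>0$ such that the following holds for every $(Y,P)$ and all data on $B$ with $\supp\rho_y\subset S$ and $\Delta_3\leq\eta$.
\begin{itemize}
\item[(a)] There is a development on a set $\cD$ with $K\subset\cD\subset J^+(\Sigma)$ which attains the data on $\cD\cap\Sigma\subset B$. For $s\geq3$,
\[
\|g-\bar g\|_{C^s(K)}+\sup_{y\in Y}\left(\|p_y-\bar p\|_{C^s(K)}+\|n_y-\bar n\|_{C^{s-1}(K)}\right)\leq C\Delta_s ,
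\]
where $C$ depends on the data only through an upper bound for $\Delta_s$.
\item[(b)] The matter in $\cD$ lies within distance $C\Delta_3$ of $\widehat S$.
\item[(c)] Let $\mathcal E\subset J^+(\Sigma)$ be a past set for $\bar g$ such that $(h,k)=(\bar h,\bar k)$ and $\rho_y=\bar\rho=0$ on $\mathcal E\cap B$. Then $g=\bar g$ and $n_y=0$ on $\mathcal E\cap\cD$.
\end{itemize}
\end{theorem}

\begin{proof}
{\em Step 1: Transfer to a torus.}
By \cite{BS} we can write $\cM=\R\times\R^3$ and $\bar g=-\bar N^2dt^2+\bar h_t$, with $\Sigma=\{t=0\}$. Let $B_R$ denote the closed ball of radius $R$ about $0$. We choose $T$ and $R_0$ with $K\subset[0,T[\,\times B_{R_0}$ and put $K'=[0,T]\times B_{R_0}$. By global hyperbolicity the causal past of a compact set meets $\{t\geq0\}$ in a compact set. So we can choose $R$ such that $|x|<R$ on $J^-(K')\cap\{t\geq0\}$. Then we choose $B\supset B_{R+1}$ such that $J^-([0,T]\times B_R)\cap\{t\geq0\}$ lies over the interior of $B$.

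Outside a neighborhood of $B$ we cut off $\bar v$ and $\bar\sigma$, and further out we deform $\bar N$ to $1$ and $\bar h_t$ to the Euclidean metric. This gives a smooth triple $\bar u$ on $[0,T]\times\T^3$, for a large torus, with $(\bar g,\bar v)\in\cU$. We choose $\Gamma^\ast$ such that $W=0$ for $\bar g$, and we define $\bar F$ such that $\bar u$ solves the reduced system. Then $\bar F^1$ and $\bar F^3$ vanish on $[0,T]\times B$, and $\bar F^2$ vanishes near the compact set $\widehat S\cap([0,T]\times B)$. We regard $\bar u$ as a family of streams which does not depend on $y$.

On $B$ we define reduced data by \eqref{dict} with $N=\bar N$ and by the four equations $W_\mu=0$, which determine $\partial_tg_{0\mu}$. For the dust data this procedure returns the reduced data of $\bar u$. We extend the difference of the two sets of reduced data to $\T^3$ by a fixed linear extension operator which is bounded on every $H^m$, cf.~\cite[Chapter~VI]{St}, and we let $F=\bar F$. Then $d_s\leq C\Delta_s$. For small $\eta$, Theorem~\ref{wp} provides a regular solution $u$ on $[0,T]\times\T^3$ which satisfies \eqref{lip}.

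{\em Step 2: The domain.}
Let $\cD$ be the chronological past of $K'$ in $[0,T]\times\T^3$ with respect to $g$. It is a past set, and it contains $K$ since $\partial_t$ is timelike. We claim that $\cD\subset[0,T]\times B_R$ if $\eta$ is small. Otherwise there are metrics converging uniformly to $\bar g$ and corresponding causal curves in $[0,T]\times B_R$ which run from $|x|=R$ to $K'$. Parameterized by $t$ they are uniformly Lipschitz continuous, so a subsequence converges. The limit is causal for $\bar g$, because the sets of causal velocities are convex and depend continuously on the metric. This contradicts the choice of $R$.

{\em Step 3: The equations.}
Suppose that $\sigma_y\neq0$ at a point of $\cD$. Followed to the past, the integral curve of $U_y$ through this point stays in $\cD$, where $\bar F^3=0$. Hence it starts at a point of $S$. By \eqref{lip} and Gronwall's lemma it stays within distance $C\Delta_3$ of the integral curve of $(1,\bar v)$ with the same starting point. For small $\eta$ the latter therefore remains over $B$ up to the time in question, and so it lies in $\widehat S$. This proves (b), and it shows that $\sigma_y\bar F^2=0$ on $\cD$ for small $\eta$. Proposition~\ref{full} and \eqref{lip} now give (a).

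For (c), consider the $\bar g$-causal past of a point of $\mathcal E\cap\cD$. It lies in $\mathcal E\cap([0,T]\times B)$. For small $\eta$ the vectors $U_y$ are timelike for $\bar g$, so both $\sigma_y$ and $\bar\sigma$ vanish on this set. By \eqref{r1}, $g-\bar g$ solves there a linear, homogeneous wave equation with principal part $\bar g^{\mu\nu}\partial_\mu\partial_\nu$ and zero data. Hence it vanishes.
\end{proof}

\subsection{The dust limit}

The data \eqref{warm} have distance $\Delta_s=\O(\epsilon^{1/2})$ from the dust data. A second application of Theorem~\ref{wp}, to the averaged streams, doubles the exponent.

\begin{theorem}\label{cold}
Let $(\cM,\bar g)$ be any dust spacetime with Cauchy hypersurface $\Sigma\cong\R^3$, and let $K\subset J^+(\Sigma)$ be compact. On a sufficiently large ball define $\mathring f_\epsilon$ by \eqref{feps} from the dust data. For small $\epsilon>0$ the data $(\bar h,\bar k,\mathring f_\epsilon)$ launch a smooth solution $(g_\epsilon,f_\epsilon)$ of the Einstein-Vlasov system on a set containing $K$, and for every $m$,
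\[
\|g_\epsilon-\bar g\|_{C^m(K)}+\|T_\epsilon-\bar T\|_{C^m(K)}\leq C_m\,\epsilon .
\]
If $\bar\rho>0$ at some point of $K\cap\Sigma$, then $\|g_\epsilon-\bar g\|_{C^2(K)}\geq c\,\epsilon$ with some $c>0$.
\end{theorem}

\begin{proof}
Existence and smoothness follow from Remark~\ref{extend}, Theorem~\ref{stab} with $S=\supp\bar\rho$, and Lemma~\ref{vlasov}. Let $u$ be the solution on the torus from the proof of Theorem~\ref{stab}. In what follows, $\O(\cdot)$ refers to every $C^m$ norm. By \eqref{lip}, $u-\bar u=\O(\epsilon^{1/2})$. We write
\[
v_y=\hat v+w_y,\qquad\sigma_y=\hat\sigma+\psi_y,\qquad\mbox{where }\hat v=\av{v},\ \hat\sigma=\av{\sigma}.
\]
Then $w$ and $\psi$ are $\O(\epsilon^{1/2})$ and have mean zero. Averaging \eqref{r2} and \eqref{r3} shows that $\hat u=(g,\hat v,\hat\sigma)$ solves the reduced system with a single stream and the forcing term
\begin{align*}
\hat F^1&=\bar F^1+\av{\sigma\,\Theta(g,v)}-\hat\sigma\,\Theta(g,\hat v),\\
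\hat F^2&=\bar F^2+\av{A(g,v)-A(g,\hat v)}\,\partial g-\av{w\cdot\partial_xw},\\
\hat F^3&=\bar F^3-\dv\av{\psi w}.
\end{align*}
In the Taylor expansions with respect to $(w,\psi)$ the linear terms have mean zero. Hence $\hat F-\bar F=\O(\epsilon)$.

On $B$ at $t=0$, the values of $g$, $\partial_tg$, and $\hat v$ equal those of $\bar u$, and $\hat\sigma-\bar\sigma=\O(\epsilon)$. This follows from \eqref{dict}, \eqref{warm}, and $\av{y}=0$. The same is true on $\T^3$, because the extension operator is linear and commutes with the average. Theorem~\ref{wp}, including its uniqueness statement, gives $\hat u-\bar u=\O(\epsilon)$. This is the estimate for the metric, and the one for $T_\epsilon$ follows from \eqref{ee}.

Finally, the trace of \eqref{ee} gives $\mathrm{Scal}=8\pi\av{n}$, and on $\Sigma$ we have $n_y=\rho_y(1-|V_y|_h^2)$. Therefore
\[
\mathrm{Scal}_{g_\epsilon}-\mathrm{Scal}_{\bar g}=-8\pi\epsilon\,\bar\rho\,\av{|y|^2}\quad\mbox{on }K\cap\Sigma ,
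\]
which implies the lower bound.
\end{proof}

A closed spacelike surface is {\em trapped} if both of its future null expansions are negative. This is an open condition on the metric in $C^1$. So every trapped surface in the future of $\Sigma$ in any dust spacetime is also trapped for $g_\epsilon$ if $\epsilon$ is small. The dust may be far from homogeneous or symmetric, as in the solutions of \cite{Sz}.

\section{Oppenheimer-Snyder type collapse without symmetry}\label{sec_os}

\subsection{The dust solution}

We use the normalization of \cite{AR}, in which the center collapses at $t=1$. Let $1<r_1\leq\frac{21}{20}$, and let $\rho_0\in C^\infty([0,\infty[)$ be non-increasing with $\rho_0=\frac1{6\pi}$ on $[0,1]$ and $\rho_0=0$ on $[r_1,\infty[$. We define
\[
m_0(\xi)=4\pi\int_0^\xi\rho_0(r)\,r^2dr,\qquad b(\xi)=\Bigl(\frac{9m_0(\xi)}{2\xi^3}\Bigr)^{1/2},\qquad M=m_0(r_1)\geq\frac29 .
\]
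The function $b$ is non-increasing and equals $1$ on $[0,1]$, while $\xi^{3/2}b$ is non-decreasing. Hence $0\leq b+\frac23\xi b'\leq1$. The dust shell with initial radius $\xi$ has at time $t<1$ the radius
\[
R(t,\xi)=\xi\,(1-tb(\xi))^{2/3},
\]
and
\[
\partial_\xi R=(1-tb)^{-1/3}\bigl(1-t(b+\tfrac23\xi b')\bigr)>0 .
\]
So we can define $m(t,R(t,\xi))=m_0(\xi)$ and $\beta=\sqrt{2m/r}$. Then $\partial_tR=-\beta(t,R)$, and with $r=|x|$,
\begin{equation}\label{pg}
\bar g=-dt^2+(dr+\beta\,dt)^2+r^2d\Omega^2,\qquad\bar p=\partial_t-\beta\,\partial_r,\qquad\bar n=\frac{\partial_rm}{4\pi r^2}
\end{equation}
is the marginally bound dust solution in Painlev\'e-Gullstrand coordinates, cf.~\cite[Section~5.1]{AR}. It is smooth on $\{t<1\}$. The field $\bar p$ is geodesic everywhere and normal to the slices $\{t=\mathrm{const}\}$. These slices are Euclidean, and on them $\bar\rho=\bar n$, $\bar V=0$, and
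\begin{equation}\label{kbar}
\bar k=\partial_r\beta\,dr^2+\frac\beta r\,(\bar h-dr^2).
\end{equation}
On compact subintervals of $[0,1[$, $\beta$ differs from its Oppenheimer-Snyder counterpart by $\O(r_1-1)$.

We fix $T\in[\frac{99}{100},1[$ and let $r_T=R(T,r_1)$. Then
\[
r_T^{3/2}\leq r_1^{3/2}-T<0.09<(2/9)^{3/2},\qquad\mbox{so that }r_T<M .
\]
For $t\geq T$ and $r>r_T$ we have $\beta=\sqrt{2M/r}$, and by this formula the solution extends to
\[
\cM=\{t<1\}\cup\{r>r_T\}\subset\R\times\R^3 .
\]
Along causal curves $|dx/dt|\leq1+\beta$ and $dr/dt\leq1-\beta$. In particular, $r$ increases towards the past where $t\geq T$ and $r_T<r<2M$. It follows that every slice $\{t=\mathrm{const}<1\}$ is a Cauchy hypersurface of $\cM$.

The spheres of constant $t$ and $r$ have the null expansions
\begin{equation}\label{theta}
\theta_\pm=\frac2r\,(\pm1-\beta).
\end{equation}
At $t=0$ we have $\beta^2\leq\frac49r_1^2<\frac12$, whereas $\beta(T,M)=\sqrt2$.

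\subsection{Formation of a trapped surface}

Here $\Sigma=\{t=0\}$, $S=\{r\leq r_1\}$, and $\Delta_s$ is the distance from the data of \eqref{pg}.

\begin{theorem}\label{collapse}
There exist a ball $B$ and $\eta>0$, depending only on $\rho_0$ and $T$, such that the following holds for every $(Y,P)$ and all data on $B$ with $\supp\rho_y\subset S$ and $\Delta_3\leq\eta$.
\begin{itemize}
\item[(a)] The solution exists on $K=[0,T]\times\{r\leq2\}$, and $\|g-\bar g\|_{C^3(K)}\leq C\Delta_3$.
\item[(b)] The initial ball $B$ contains no trapped surface.
\item[(c)] The sphere $\{t=T,\ r=M\}$ is trapped and encloses all the matter.
\item[(d)] If the data are the restriction of smooth Einstein-Vlasov data on $\R^3$ with compactly supported $\mathring f$, then the maximal development of the latter is future null geodesically incomplete.
\end{itemize}
\end{theorem}

\begin{proof}
Part (a) is Theorem~\ref{stab}~(a). The sphere in (c) is trapped for $\bar g$ by \eqref{theta}, and hence for $g$ if $\eta$ is small. By Theorem~\ref{stab}~(b) the matter does not leave $K$ before the time $T$, and at that time it lies in $r\leq r_T+C\eta<M$.

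The outgoing null expansion of a surface in the initial slice is its mean curvature minus the trace of $k$ over its tangent plane. Since $(h,k)$ is $C\eta$-close to $(\bar h,\bar k)$ in $C^1(B)$, the coordinate spheres in $B$ satisfy
\[
r\,\theta_+\geq2(1-\beta)-C\eta>0 .
\]
Any closed surface in $B$ touches one of these spheres from the inside, at a point where $r$ is maximal on the surface. There the two surfaces have the same tangent plane, and the mean curvature of the given surface is at least that of the sphere. So one of its null expansions is positive at that point, and (b) follows.

By {\sc Penrose}'s theorem \cite{Pe}, a spacetime with a non-compact Cauchy hypersurface and a trapped surface which satisfies the null energy condition is future null geodesically incomplete. With Lemma~\ref{vlasov} this gives (d).
\end{proof}

\begin{remark}\label{examples}
Admissible data without symmetry are easy to write down. We add to $(\bar h,\bar k)$ an arbitrary pair of smooth symmetric tensors which are supported in $\{r\leq1\}$ and have $H^7$ norm at most $\eta'$. Then we define $\rho$ and $\rho V$ by \eqref{constr}, with $V=0$ for $r\geq1$. Since $\bar\rho=\frac1{6\pi}$ on the unit ball, these are dust data if $\eta'$ is small. The smooth Vlasov data \eqref{feps} built from them satisfy $\Delta_3\leq C(\eta'+\epsilon^{1/2})$. So the theorem applies with one fixed $\eta'$ for all small $\epsilon$, and to the dust data as well.
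\end{remark}

\subsection{A rotating black hole with a curvature singularity}

We use the Kerr metric in the form found by {\sc Doran} \cite{Do}. With $\varrho^2=r^2+a^2\cos^2\theta$ it reads
\begin{align*}
g_{M,a}={}&-dt^2+\Bigl(\frac{\varrho\,dr}{\sqrt{r^2+a^2}}+\frac{\sqrt{2Mr}}{\varrho}\,(dt-a\sin^2\theta\,d\varphi)\Bigr)^2\\
&+\varrho^2d\theta^2+(r^2+a^2)\sin^2\theta\,d\varphi^2 .
\end{align*}
It is smooth in $(a,x)$ for $x\neq0$, and for $a=0$ it is \eqref{pg} with $m=M$. Its horizons lie at $r_\pm=M\pm\sqrt{M^2-a^2}$.

In this subsection we assume in addition that
\begin{equation}\label{edge}
\rho_0>0\mbox{ on }[0,r_1[\,,\quad\mbox{and }(M-m_0)/\rho_0\mbox{ extends smoothly to }[0,r_1].
\end{equation}
The second condition holds, for example, if just below $r_1$ the function $\rho_0$ is a multiple of $\xi^{-2}(r_1-\xi)^{-2}e^{-1/(r_1-\xi)}$.

\begin{theorem}\label{kerr}
Assume \eqref{edge} and let $B=\{r\leq r_2\}$ with $r_2\geq2$. For all sufficiently small $|a|$ and $\epsilon>0$ there exist smooth Einstein-Vlasov data on $\R^3$, with compactly supported $\mathring f$, which have the following properties.
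\begin{itemize}
\item[(a)] On $B$ they are given by streams with $\Delta_s=\O(|a|+\epsilon^{1/2})$ for every $s$. Outside a compact set they are the data of a slice $\{t=\mathrm{const}\}$ of $g_{M,a}$. They contain no trapped surface.
\item[(b)] Their maximal development contains the region $\{t\geq T,\ r>r_T\}$ of the Kerr spacetime $g_{M,a}$, where $r_-<r_T<r_+$. So a black hole of mass $M$ and angular momentum $aM$ forms, and for $t\geq T$ its event horizon is the future complete null hypersurface $r=r_+$.
\item[(c)] Inside the black hole there is a timelike geodesic of finite length along which the Kretschmann scalar tends to infinity.
\end{itemize}
\end{theorem}

\begin{proof}
{\em Step 1: Data at time $T$.}
In this step all barred quantities, $\beta$, and $m$ are taken at $t=T$. Let $(h_a,k_a)$ be the data of $g_{M,a}$ on $\{t=T\}$, let $\nu=dr/|dr|_{h_a}$, and put
\[
w=\beta-\sqrt{2M/r},\qquad\kappa=w'\,\nu\otimes\nu+\frac wr\,(h_a-\nu\otimes\nu).
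\]
The pair $(h_a,k_a+\kappa)$ equals the Kerr data for $r\geq r_T$. By \eqref{kbar} it equals $(\bar h,\bar k)$ for $a=0$. We define $\rho$ and $j=\rho V$ from this pair by \eqref{constr}. Since the Kerr data are vacuum data,
\begin{align*}
16\pi\rho&=2\bigl(\tr k_a\,\tr\kappa-(k_a,\kappa)_{h_a}\bigr)+\frac{4ww'}r+\frac{2w^2}{r^2},\\
8\pi j&=-\mathrm{div}_{h_a}\Bigl(\frac{2w}r\,\nu\otimes\nu+\bigl(w'+\frac wr\bigr)(h_a-\nu\otimes\nu)\Bigr).
\end{align*}
The derivative $w''$ does not occur in $j$, because $h_a-\nu\otimes\nu$ annihilates the gradient of $r$. The terms quadratic in $w$ do not depend on $a$, and $(\rho,j)=(\bar\rho,0)$ for $a=0$. Hence
\[
(\rho-\bar\rho,\,j)=a\,(wX_1+w'X_2),
\]
where $X_1$ and $X_2$ are smooth in $(a,x)$ for $x\neq0$. Now
\[
w=\frac{2(m-M)}{r\,(\beta+\sqrt{2M/r})},\qquad m'=4\pi r^2\bar\rho,\qquad\bar\rho=\frac{\xi^2\rho_0(\xi)}{R^2\,\partial_\xi R}\ \mbox{ at }r=R(T,\xi).
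\]
So by \eqref{edge} the quotients $w/\bar\rho$ and $w'/\bar\rho$ extend smoothly to $r=r_T$.

Let $r_c=(1-T)^{2/3}$ be the radius of the homogeneous core. Let $\chi(r)$ be a smooth cut-off with $\chi=0$ for $r\leq\frac23r_c$ and $\chi=1$ for $r\geq r_c$. We put
\[
(h,k)=(1-\chi)\,(\bar h,\bar k)+\chi\,(h_a,k_a+\kappa)
\]
and define $(\rho,j)$ from this pair by \eqref{constr}. On the core $\bar\rho$ is a positive constant. Together with the above this shows that $\rho/\bar\rho-1$ and $j/\bar\rho$ are smooth on $\{r\leq r_T\}$ and are $\O(a)$ in every $C^m$ norm. Thus $\rho\geq0$, and $V=j/\rho$ extends to a smooth, compactly supported vector field on $\R^3$ which is $\O(a)$. For $r\geq r_T$ both $\rho$ and $j$ vanish.

We apply \eqref{warm} to these dust data. The result is a set of smooth Einstein-Vlasov data on $\Sigma_T=\{t=T\}$, whose distance from the data of \eqref{pg} on $\Sigma_T$ is $\O(|a|+\epsilon^{1/2})$ on every ball. Let $\cM'$ be their maximal development, in both time directions.

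{\em Step 2: The past.}
We choose a smooth function $\tau(r)$ with $0\leq\tau'<1$ such that $\tau=0$ for $r\leq r_2$ and $\tau=T$ for $r\geq r_2+2$. The hypersurface $\Sigma'=\{t=\tau(r)\}$ is spacelike for $\bar g$, since its conormal has squared length $\tau'^2-(1+\beta\tau')^2<0$. We apply Theorem~\ref{stab}, with time reversed, to $\Sigma_T$ and $K=[0,T]\times\{r\leq r_2+3\}$.

For small $|a|$ and $\epsilon$ it follows that $\cM'$ contains the compact lens between $\Sigma'$ and $\Sigma_T$, and that $\Sigma'$ is spacelike. An inextendible causal curve which meets the lens enters it through $\Sigma'$ and leaves it through $\Sigma_T$, and outside the lens the two hypersurfaces coincide. So $\Sigma'$ is a Cauchy hypersurface of $\cM'$. The data in the theorem are those induced on $\Sigma'$. Their particle density is the image of a compactly supported one under the geodesic flow, and the first two claims in (a) follow from Theorem~\ref{stab}~(a) and Step~1.

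All coordinate spheres in $\Sigma'$ have $\theta_+>0$. For $r\leq r_2+2$ this follows from \eqref{theta} and the closeness of $g$ to $\bar g$, since $\beta^2<\frac12$ on $\Sigma'$. For larger $r$ the data are those of Kerr. There, by scaling, $r\theta_+$ is a continuous function of $M/r\in[0,M/2]$, $a/r$, and the angles, and it is positive for $a=0$. The tangency argument from the proof of Theorem~\ref{collapse} completes the proof of (a).

{\em Step 3: The exterior.}
For small $|a|$ we have $r_-<r_T<M<r_+$. In the Kerr region $\{t\geq T,\ r>r_T\}$ the coordinate speed of light is bounded, and along causal curves $r$ increases towards the past where $r<r_+$. So this region is a development of the data on $\Sigma_T\cap\{r>r_T\}$, and it embeds into $\cM'$. A causal curve which is followed to the past from a point with $r>r_+$ stays in $\{r>r_+\}$ until it reaches $\Sigma_T$. Hence no other point of $J^+(\Sigma_T)$ is visible from infinity. This proves (b).

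{\em Step 4: The singularity.}
On $\Sigma_T\cap\{r\leq\frac23r_c\}$ the metric $h$ is Euclidean, $k=\lambda h$ with $\lambda=\frac2{3(1-T)}$, and the particle density is a function $f_0(|q|)$. These are the data of the homogeneous solution
\[
g=-dt^2+\gamma(t)^2|dx|^2,\qquad f=f_0(\gamma(t)|q|),
\]
cf.~\cite[Section~5.2]{AR}, where $\gamma(T)=1$ and
\[
\dot\gamma=-\gamma\sqrt{\tfrac{8\pi}3\rho(\gamma)},\qquad\rho(\gamma)=\gamma^{-4}\int\sqrt{\gamma^2+|q|^2}\,f_0(|q|)\,dq .
\]
Here $\frac{8\pi}3\rho(1)=\lambda^2$, and $\rho(\gamma)\geq\gamma^{-3}\rho(1)$ for $\gamma\leq1$. Thus $-\dot\gamma\geq\lambda\gamma^{-1/2}$, and $\gamma$ reaches $0$ at a finite time $t_\ast$. Moreover,
\[
\int_T^{t_\ast}\frac{dt}\gamma\leq\int_0^1\frac{d\gamma}{\lambda\gamma^{1/2}}=3(1-T)<\frac23\,r_c ,
\]
because $1-T<(2/9)^3$. So the whole geodesic $\{x=0,\ T\leq t<t_\ast\}$ lies in the domain of dependence of the ball $\{r<\frac23r_c\}$, which embeds into $\cM'$. By Step~3 the geodesic is inside the black hole. Along it the Kretschmann scalar equals
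\[
12\left((\ddot\gamma/\gamma)^2+(\dot\gamma/\gamma)^4\right)\geq12\lambda^4\gamma^{-6},
\]
which tends to infinity as $t\to t_\ast$.
\end{proof}

\subsection{The final state of general perturbations}

A general perturbation emits gravitational waves, so its exterior can at best approach a Kerr metric. Once the matter lies within the radius $M$, this is a question about the vacuum equations. We use the following special case of \cite[Theorem~1.1]{Hi}, which at present is a preprint; see \cite{KS} for the earlier stability theorem for small angular momentum.

\medskip
\noindent{\em On the Schwarzschild spacetime of mass $M$ there is a time function $\tilde t$, regular across the future horizon, such that $\partial_{\tilde t}$ is the static Killing field and $\tilde t$ is the Schwarzschild time for large $r$. There is an integer $d$ with the following property. Let smooth vacuum data on $\widetilde\Sigma=\{\tilde t=0,\ r\geq M\}$ agree with the Schwarzschild data outside a fixed compact set and be sufficiently close to them in $H^d$. Then their maximal development contains a region $\{\tilde t\geq0,\ r\geq M\}$ in which the metric converges to a nearby subextremal Kerr metric, with error $\O(\tilde t^{-2})$ on spatially compact sets.}
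\medskip

\begin{cor}\label{settle}
Let $r_2\geq2$. There exist a ball $B$, an integer $s$, and $\eta>0$, all independent of $(Y,P)$, with the following property. Let smooth Einstein-Vlasov data on $\R^3$ be given by streams with $\supp\rho_y\subset S$, with $(h,k)=(\bar h,\bar k)$ for $r\geq r_2$, and with $\Delta_s\leq\eta$. Then their maximal development contains a vacuum region $\{\tilde t\geq0,\ r\geq M\}$ which settles down to a subextremal Kerr black hole in the above sense.
\end{cor}

\begin{proof}
The difference $t-\tilde t$ depends only on $x$, and it is asymptotic to $2\sqrt{2Mr}$ as $r\to\infty$. After a time translation we may therefore assume that $\widetilde\Sigma\subset\{t\geq T,\ r\geq M\}\subset\cM$. Since $dr/dt\leq1$ along causal curves, $\mathcal E=\{t\geq0,\ r>r_2+t\}$ is a past set for $\bar g$. It contains $\widetilde\Sigma\cap\{r\geq r_3\}$ for some $r_3$.

We apply Theorem~\ref{stab} to a compact set $K$ which contains $\Sigma\cap\{r\leq r_2\}$ and a neighborhood of $\widetilde\Sigma\cap\{r\leq r_3\}$. By part (c) of that theorem, the solution on $\cD$ and the vacuum metric $\bar g$ on $\mathcal E$ fit together to a development of the given data, and this development contains $\widetilde\Sigma$. The data induced on $\widetilde\Sigma$ equal the Schwarzschild data for $r\geq r_3$. For small $\eta$ they are vacuum data, by part (b) and $r_T<M$. By part (a) with $s=\max(d+1,3)$ they are $C\eta$-close to the Schwarzschild data in $H^d$. So the quoted theorem applies.
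\end{proof}

The corollary covers the data of Remark~\ref{examples}, with $H^7$ replaced by $H^{s+4}$, uniformly as $\epsilon\to0$.

\begin{thebibliography}{99}

\bibitem{An} {\sc H.~Andr\'easson}, Black hole formation from a complete regular past for collisionless matter. {\em Ann.\ Henri Poincar\'e} {\bf 13}, 1511--1536 (2012).

\bibitem{AKR} {\sc H.~Andr\'easson, M.~Kunze, G.~Rein}, The formation of black holes in spherically symmetric gravitational collapse. {\em Math.\ Ann.} {\bf 350}, 683--705 (2011).

\bibitem{AR10} {\sc H.~Andr\'easson, G.~Rein}, Formation of trapped surfaces for the spherically symmetric Einstein-Vlasov system. {\em J.\ Hyperbolic Differ.\ Equ.} {\bf 7}, 707--731 (2010).

\bibitem{AR} {\sc H.~Andr\'easson, G.~Rein}, Oppenheimer-Snyder type collapse for a collisionless gas. {\em Commun.\ Math.\ Phys.} {\bf 406}, 284 (2025); arXiv:2410.06701.

\bibitem{AMY} {\sc N.~Athanasiou, P.~Mondal, S.-T.~Yau}, The Einstein-Vlasov system in a large data regime. arXiv:2510.12429.

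\bibitem{Ba} {\sc A.~Baradat}, Nonlinear instability in Vlasov type equations around rough velocity profiles. {\em Ann.\ Inst.\ H.\ Poincar\'e C} {\bf 37}, 489--547 (2020).

\bibitem{BEH} {\sc A.~Baradat, L.~Ertzbischoff, D.~Han-Kwan}, Multiphasic formulation of Vlasov equations and applications. arXiv:2609.12659.

\bibitem{BS} {\sc A.~N.~Bernal, M.~S\'anchez}, Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions. {\em Lett.\ Math.\ Phys.} {\bf 77}, 183--197 (2006).

\bibitem{CB71} {\sc Y.~Choquet-Bruhat}, Probl\`eme de Cauchy pour le syst\`eme int\'egro-diff\'erentiel d'Einstein-Liouville. {\em Ann.\ Inst.\ Fourier} {\bf 21}, 181--201 (1971).

\bibitem{CBF} {\sc Y.~Choquet-Bruhat, H.~Friedrich}, Motion of isolated bodies. {\em Class.\ Quantum Grav.} {\bf 23}, 5941--5949 (2006).

\bibitem{Do} {\sc C.~Doran}, New form of the Kerr solution. {\em Phys.\ Rev.\ D} {\bf 61}, 067503 (2000).

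\bibitem{FOW} {\sc D.~Fajman, M.~Ofner, Z.~Wyatt}, Slowly expanding stable dust spacetimes. arXiv:2107.00457.

\bibitem{CB58} {\sc Y.~Four\`es-Bruhat}, Th\'eor\`emes d'existence en m\'ecanique des fluides relativistes. {\em Bull.\ Soc.\ Math.\ France} {\bf 86}, 155--175 (1958).

\bibitem{Gr} {\sc E.~Grenier}, Oscillations in quasineutral plasmas. {\em Commun.\ Partial Differential Equations} {\bf 21}, 363--394 (1996).

\bibitem{HS} {\sc M.~Had\v zi\'c, J.~Speck}, The global future stability of the FLRW solutions to the dust-Einstein system with a positive cosmological constant. {\em J.\ Hyperbolic Differ.\ Equ.} {\bf 12}, 87--188 (2015).

\bibitem{Hi} {\sc P.~Hintz}, Nonlinear stability of subextremal Kerr black holes. arXiv:2606.28253.

\bibitem{KU} {\sc C.~Kehle, R.~Unger}, Event horizon gluing and black hole formation in vacuum: the very slowly rotating case. {\em Adv.\ Math.} {\bf 452}, 109816 (2024).

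\bibitem{KS} {\sc S.~Klainerman, J.~Szeftel}, Kerr stability for small angular momentum. {\em Pure Appl.\ Math.\ Q.} {\bf 19}, 791--1678 (2023).

\bibitem{OS} {\sc J.~R.~Oppenheimer, H.~Snyder}, On continued gravitational contraction. {\em Phys.\ Rev.} {\bf 56}, 455--459 (1939).

\bibitem{Pe} {\sc R.~Penrose}, Gravitational collapse and space-time singularities. {\em Phys.\ Rev.\ Lett.} {\bf 14}, 57--59 (1965).

\bibitem{RT} {\sc G.~Rein, L.~Taegert}, Gravitational collapse and the Vlasov-Poisson system. {\em Ann.\ Henri Poincar\'e} {\bf 17}, 1415--1427 (2016).

\bibitem{Ren} {\sc A.~D.~Rendall}, Cosmic censorship and the Vlasov equation. {\em Class.\ Quantum Grav.} {\bf 9}, L99--L104 (1992).

\bibitem{Ri} {\sc H.~Ringstr\"om}, {\em On the Topology and Future Stability of the Universe}. Oxford University Press 2013.

\bibitem{Sa} {\sc T.~Salvi}, Semi-classical limit of the massive Klein-Gordon-Maxwell system toward the relativistic Euler-Maxwell system via an adapted modulated energy method. Preprint (2025).

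\bibitem{SB} {\sc R.~Sta\'nczy, D.~Bors}, Trapping from rest for relativistic fermionic King data. arXiv:2612.20737.

\bibitem{St} {\sc E.~M.~Stein}, {\em Singular Integrals and Differentiability Properties of Functions}. Princeton University Press 1970.

\bibitem{Sz} {\sc P.~Szekeres}, Quasispherical gravitational collapse. {\em Phys.\ Rev.\ D} {\bf 12}, 2941--2948 (1975).

\bibitem{Ta} {\sc M.~E.~Taylor}, {\em Partial Differential Equations III}. Second edition, Springer 2011.

\bibitem{To} {\sc A.~Touati}, The reverse Burnett conjecture for null dusts. arXiv:2402.17530.

\end{thebibliography}
\end{document}
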